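# Polynomial degree bounds in Hilbert's 17th problem for copositive matrices and quadratic optimization

Claude

*Autonomous unpublished manuscript*

**Abstract**
We consider sum-of-squares certificates for the minimum of a quadratic polynomial over a polytope with $n$ facets. Exact certificates without a multiplier need not exist in any degree. With a multiplier they always exist, but the best published degree bound is a tower of five exponentials. We show that a degree polynomial in $n$ suffices, whatever the coefficients. In particular, Hilbert's 17th problem has a solution of polynomial degree for all even quartic forms, a class for which deciding nonnegativity is coNP-complete. The multiplier can be taken with nonnegative coefficients, and we show that its degree must grow at least linearly in $n$. Furthermore, we give an explicit multiplier, independent of the instance, for which the resulting semidefinite hierarchy on the simplex converges exponentially fast.

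## 1 Introduction

Let $K=\{y\in\mathbb R^d: g_1(y)\ge0,\dots,g_n(y)\ge0\}$ be a polytope with nonempty interior, given by nonconstant affine functions. We rescale these so that $g_1+\dots+g_n=1$. For a polynomial $f$ of degree at most two, we are interested in certified lower bounds on

$$f_{\min}=\min_{y\in K}f(y).\tag{1}$$

The basic case is the standard simplex. There, (1) amounts to deciding whether a symmetric matrix $M$ is *copositive*, i.e., whether $x^TMx\ge0$ on $\mathbb R^n_{\ge0}$. This question is coNP-complete [13].

Let $\mathcal P_r$ be the cone of forms of degree $r$ in $x_1,\dots,x_n$ with nonnegative coefficients. Following [17], set

$$\mathcal Q_r=\mathcal P_{r+2}+\Big\{\sum_{|\beta|=r}x^\beta\,x^TP_\beta x:\ P_\beta\succeq0\Big\}.\tag{2}$$

Substituting $g_j$ for $x_j$ gives cones $\mathcal P_r(g)$ and $\mathcal Q_r(g)$ of polynomials that are nonnegative on $K$. The latter is contained in Schmüdgen's preordering truncated at degree $r+2$. The usual lower bounds are

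$$f_{(r)}=\sup\{t: f-t\in\mathcal Q_r(g)\}.\tag{3}$$

As in Hilbert's 17th problem, one may also allow a multiplier:

$$f^{\rm mul}_{(r)}=\sup\{t:\ \sigma\cdot(f-t)\in\mathcal Q_r(g)\text{ for some nonzero }\sigma\in\mathcal P_r(g)\}.\tag{4}$$

For fixed $t$, the condition in (4) is a semidefinite feasibility problem. Since $1\in\mathcal P_r(g)$, and every admissible $\sigma$ is positive on the interior of $K$, we have $f_{(r)}\le f^{\rm mul}_{(r)}\le f_{\min}$. We ask at which level $r$ the bound (4) becomes exact.

### 1.1 Previous work

Slot and Laurent [20] analyzed Lasserre's measure-based upper bounds, and singled out the analysis of the lower bounds as an important open question. For certificates without a multiplier, the worst-case rates were recently announced in [22]; see also [26]. They are $\Theta(\log^2r/r^2)$ for Schmüdgen certificates, $\Theta(\log^4r/r^2)$ for Putinar certificates, and $\Theta(1/r^4)$ under a constraint qualification. All of them are inverse polynomial in $r$.

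For copositive matrices, Parrilo [16] proposed the multiplier $(x_1+\dots+x_n)^r$, which on the simplex equals $1$. A rate in $O(1/r)$ was shown in [5]. For $n=5$, every copositive matrix is certified by some such power [19]. For $n\ge6$, some copositive matrices are not certified by any of them [10]. Moreover, the copositive cone is not a spectrahedral shadow when $n\ge5$ [4], so no single multiplier can serve for all matrices. Finite convergence can be obtained by adding optimality conditions to the constraints [15], but this gives a different type of certificate.

If the multiplier may depend on the instance, exact certificates exist by the theorems of Artin [1] and Krivine–Stengle [21], with a multiplier that is a sum of squares or lies in the preordering. The best published degree bound is that of Lombardi, Perrucci and Roy [11]. For Hilbert's 17th problem in $n$ variables and degree $D$ it reads

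$$2^{2^{2^{D^{4^n}}}}.$$

The best published lower bound for quartics is linear in $n$ [2]. We know of no better published upper bound for copositive matrices. The bounds that come from Pólya's theorem [18] are much smaller, but they require strict positivity and blow up as the minimum tends to zero.

### 1.2 New results

Our main result is a polynomial degree bound that does not depend on the entries of the matrix.

**Theorem 1** *For each $n$ there is an integer $r(n)=O(n^{21})$ with the following property. For every copositive $n\times n$ matrix $M$ there is a nonzero $\sigma\in\mathcal P_{r(n)}$ such that $\sigma\cdot x^TMx\in\mathcal Q_{r(n)}$.*

Replacing $x_i$ by $x_i^2$ turns both $\sigma$ and the product into sums of squares. This gives the following.

**Corollary 1** *Every nonnegative even quartic form $\sum_{i,j}M_{ij}x_i^2x_j^2$ is a quotient of two sums of squares of degree $O(n^{21})$.*

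The theorem also transfers to arbitrary polytopes, with no regularity assumption.

**Corollary 2** *For every polytope $K$ as above and every $f$ of degree at most two, we have $f^{\rm mul}_{(r)}=f_{\min}$ for all $r\ge r(n)$, and the supremum in (4) is attained.*

In copositive programming the matrix $M$ is a variable, so one wants a multiplier that is fixed in advance. By [4] an error is then unavoidable. We show that it can be made exponentially small, using the same cone $\mathcal Q_r$.

**Theorem 2** *Set*

$$\sigma_r=\sum_{|\beta|=r}\exp\Big(-\frac{\|\beta\|_2^2}{1400\,n^2}\Big)x^\beta,\qquad \delta_r=2000\,n^4\exp\Big(-\frac{r}{700\,n^3}\Big).$$

*For every copositive $n\times n$ matrix $M$ with entries in $[-1,1]$, and every $r$, we have*

$$\sigma_r\cdot\big(x^TMx+\delta_r(\mathbf 1^Tx)^2\big)\in\mathcal Q_r.$$

Thus quadratic optimization over the simplex is solved to accuracy $\varepsilon$ at level $O(n^3\log(n/\varepsilon))$ of a semidefinite hierarchy.

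Finally, polynomial growth in Theorem 1 is necessary, even for much more general multipliers.

**Theorem 3** *Let $K$ be a regular $n$-gon inscribed in the unit circle, and let $f=1-\|y\|^2$. Suppose $\sigma f=\rho$, where $\sigma\ne0$, and $\sigma,\rho$ are sums of terms $g^\beta p^2$ with $|\beta|+2\deg p\le D$. Then $D\ge n/2$. In particular, the level in Theorem 1 and Corollary 2 must be at least $n/2-2$.*

### 1.3 Approach and discussion

The starting point is that a copositive form has a simple certificate near any point, provided distances are measured in logarithmic coordinates. This is closely related to the use of Dikin ellipsoids in nonconvex quadratic programming [24]. The difficulty is to combine the local certificates into one identity of low degree.

For Theorem 2 only a bounded range of scales matters, and a discrete Gaussian does the gluing. It plays the role that needle polynomials play in [20]. Its geometric spacing of scales recalls Newman's rational approximations [14].

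For Theorem 1 all scales must be treated at once. We use Schur complements with respect to principal submatrices of nearly maximal volume, an idea from numerical linear algebra [7, 12]. There are exponentially many of these. Nevertheless, the right one can be selected at every point by monomial weights of polynomial degree. What remains is a form that is positive with an inverse-polynomial margin relative to the absolute values of its own terms.

For such forms we prove a scale-invariant version of Pólya's theorem. The existence of positive multipliers in this setting goes back to Handelman [9]. Our multiplier is built from Gurvits' capacity [8], and it resembles the toric Bernstein polynomials of Zelditch [25].

### 1.4 Outline

Section 2 contains the variant of Pólya's theorem. We prove Theorem 1 and Corollary 2 in Sect. 3, and Theorem 2 in Sect. 4. In Sect. 5 we prove Theorem 3 and discuss the restriction to quadratic objectives. The case $n=1$ is trivial, so we assume $n\ge2$ throughout.

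## 2 A scale-invariant version of Pólya's theorem

For a Laurent polynomial $R=\sum_\alpha a_\alpha x^\alpha$, write $\widehat R=\sum_\alpha|a_\alpha|x^\alpha$. On the positive orthant, the operation $R\mapsto\widehat R$ is subadditive and submultiplicative.

**Theorem 4** *Let $R$ be a nonzero form of degree $D$ in $n$ variables, with $R\ge\varepsilon\widehat R$ on $\mathbb R^n_{>0}$ for some $0<\varepsilon\le1$. For an integer $k\ge n^2/\varepsilon^2$, set*

$$\operatorname{cap}(\beta)=\inf_{x>0}\frac{\widehat R(x)^k}{x^\beta},\qquad \sigma=\sum_{|\beta|=kD}\operatorname{cap}(\beta)\,x^\beta .$$

*Then $\sigma\ne0$, and $\sigma R$ has nonnegative coefficients.*

**Proof** Let $P$ be the Newton polytope of $R$. The capacity vanishes outside $kP$ and is positive at the vertices of $kP$, so $\sigma\neq0$. The coefficient of $x^\gamma$ in $\sigma R$ is $\sum_\alpha a_\alpha\operatorname{cap}(\gamma-\alpha)$. It is zero unless $\mu=\gamma/(k+1)$ lies in $P$.

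We may assume that $\mu$ lies in the relative interior of $P$. Indeed, let $F$ be the face containing $\mu$ in its relative interior. Only exponents $\alpha\in F$ with $\gamma-\alpha\in kF$ contribute to the coefficient. Let $R_F$ be the part of $R$ supported on $F$. Letting $\log x$ tend to infinity in a direction that exposes $F$, we see that $R_F\ge\varepsilon\widehat{R_F}$, and that $R$ and $R_F$ have the same capacities on $kF$. So we can replace $R$ by $R_F$.

The function $\widehat R(x)/x^\mu$ now has a minimizer $c>0$. Consider a random exponent $\alpha$ with probabilities $|a_\alpha|c^\alpha/\widehat R(c)$. By stationarity, $\xi_\alpha=\alpha-\mu$ has mean zero. Substituting $x_i=c_ie^{t_i}$ gives

$$\operatorname{cap}(\gamma-\alpha)=\widehat R(c)^kc^{\alpha-\gamma}\rho_\alpha,\qquad \rho_\alpha=\inf_t\big(\mathbb E\,e^{\langle t,\xi\rangle}\big)^ke^{\langle t,\xi_\alpha\rangle}\le1 .$$

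The coefficient of $x^\gamma$ is therefore a positive multiple of

$$\mathbb E[\operatorname{sgn}(a_\alpha)\rho_\alpha]\ \ge\ \frac{R(c)}{\widehat R(c)}-\mathbb E[1-\rho_\alpha]\ \ge\ \varepsilon-\mathbb E[1-\rho_\alpha].\tag{5}$$

It remains to show that $\mathbb E[1-\rho_\alpha]\le n/\sqrt k$.

We may restrict $t$ to the span of the $\xi_\alpha$. On this space, $\|t\|=\mathbb E|\langle t,\xi\rangle|$ is a norm. By Auerbach's lemma there is a basis $(t_i)$ of unit vectors in which every $t$ has coordinates of modulus at most $\|t\|$. Put $b_\alpha=\sum_i|\langle t_i,\xi_\alpha\rangle|$. Then

$$|\langle t,\xi_\alpha\rangle|\le b_\alpha\|t\|,\qquad \mathbb E\,b_\alpha\le n .\tag{6}$$

Let $Y=\langle t,\xi\rangle$ and $0\le u\le\frac12$. The function $h=1+u(\operatorname{sgn}Y-\mathbb E\operatorname{sgn}Y)$ is a probability density. Jensen's inequality and the bound $h\log h\le h(h-1)$ give

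$$\log\mathbb E\,e^Y\ge\mathbb E[hY]-\mathbb E[h\log h]\ge u\|t\|-u^2 .$$

If $b_\alpha\le\sqrt k$, we may take $u=b_\alpha/k$, since $k\ge4$. Together with (6), this yields $\log\rho_\alpha\ge-b_\alpha^2/k$, and hence $1-\rho_\alpha\le b_\alpha/\sqrt k$. The last inequality is trivial when $b_\alpha>\sqrt k$. Taking expectations shows that (5) is nonnegative. □

## 3 Degree analysis for the hierarchy with multipliers

The cones $\mathcal Q_r$ and $\mathcal Q_r(g)$ are closed. Indeed, each is a finite sum of closed cones of polynomials that are nonnegative on the simplex, respectively on $K$. Integration over that set bounds every summand in terms of the sum.

Let $M$ be copositive and write $q(x)=x^TMx$. If $M\succeq0$ there is nothing to prove, so assume $M\not\succeq0$. For $x>0$ put

$$A=A(x)=\operatorname{Diag}(x)\,M\operatorname{Diag}(x),\qquad \lambda=\lambda(x)=-\lambda_{\min}(A)>0 .$$

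Copositivity is used only through the following observation.

**Lemma 1** *We have $u^TAu\ge\lambda/4$ whenever $\|u-\mathbf 1\|_\infty\le\frac12$. Moreover, $\lambda(x)$ is homogeneous of degree two and nondecreasing in each $x_i$.*

**Proof** Let $v$ be a unit eigenvector of $A$ for the eigenvalue $-\lambda$. Both vectors $u\pm v/2$ are nonnegative. Averaging the values of the copositive matrix $A$ at these two vectors gives $u^TAu-\lambda/4\ge0$. The second claim follows from $\lambda(x)=\max_{v\ne0}(-v^TMv)/\sum_iv_i^2x_i^{-2}$. □

To prove Theorem 1 we may assume that all principal minors of $M$ are nonzero. Otherwise, apply the result to $M+\varepsilon I$, normalize the multiplier by $\sigma(\mathbf 1)=1$, and let $\varepsilon\to0$, using that $\mathcal Q_r$ is closed.

### 3.1 Dominant principal submatrices

For $T\subseteq[n]$, let $A_T$ be the principal submatrix and $A/T$ its Schur complement. The empty matrix counts as positive definite, with determinant $1$. Given $\theta>0$ and $\kappa\ge1$, we call $T$ *$(\theta,\kappa)$-dominant* if

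$$|\det A_{U}|\,\theta^{-|U|}\le\kappa\,|\det A_T|\,\theta^{-|T|}\qquad\text{for all }U\subseteq[n].$$

**Lemma 2** *Let $T$ be $(\theta,\kappa)$-dominant.*

1. *All entries of $\theta A_T^{-1}$, $A_T^{-1}A_{T,T^c}$ and $\theta^{-1}(A/T)$ have modulus at most $2\kappa$.*
2. *If $M_T\succ0$, then $\lambda\le\|A/T\|\le2n\kappa\theta$.*
3. *If $M_T\not\succ0$, then $\lambda\ge\theta/(2n\kappa)$.*

**Proof** Consider the symmetric matrix

$$B=\begin{pmatrix}-\theta A_T^{-1}&A_T^{-1}A_{T,T^c}\\ A_{T^c,T}A_T^{-1}&\theta^{-1}(A/T)\end{pmatrix}.$$

Up to the signs of its rows, it is the principal pivot transform of $A/\theta$ at $T$. Tucker's formula for the minors of this transform (see [23]) states that

$$|\det B_U|=\frac{|\det(A/\theta)_{T\triangle U}|}{|\det(A/\theta)_T|}.$$

So all principal minors of $B$ have modulus at most $\kappa$. The minors of order one and two give $|B_{ii}|\le\kappa$ and $B_{ij}^2\le\kappa^2+\kappa$, which proves (1).

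If $M_T\succ0$, then $u^TAu\ge u_{T^c}^T(A/T)u_{T^c}$ for all $u$, and (2) follows. Otherwise $A_T$ has a negative eigenvalue. Its modulus is at least $1/\|A_T^{-1}\|\ge\theta/(2n\kappa)$, and (3) follows by interlacing. □

### 3.2 Selection by monomial weights

We need two dominant sets at each point: one at a threshold $\theta$ comparable to $\lambda$, and one at the larger threshold $\Gamma\theta$, where

$$\Gamma=336\,n^4 .$$

For a pair $v=(T,S)$ of subsets of $[n]$, put

$$m(v)=|T|+|S|,\qquad \mu_v(x)=|\det A_T|\,|\det A_S|\,\Gamma^{-|S|}.$$

As a function of $x$, $\mu_v$ is a positive multiple of the square of a monomial of degree $m(v)$.

A *path* is a sequence $\pi=(v_0,\dots,v_l)$ of pairs $v_j=(T_j,S_j)$ such that the numbers $m_j=m(v_j)$ satisfy $0=m_0<\dots<m_l=2n$. There are at most $N=(4^n+1)^{2n}$ paths. Let $h_\pi$ be the piecewise linear function on $[0,2n]$ through the points $(m_j,\log\mu_{v_j}(x))$. Define

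$$w_\pi(x)=\exp\int_0^{2n}h_\pi=\prod_{j<l}\big(\mu_{v_j}\mu_{v_{j+1}}\big)^{(m_{j+1}-m_j)/2}.$$

This is a positive multiple of a monomial of degree $4n^2$. Finally, set

$$w(x)=\max_\pi w_\pi(x),\qquad \kappa_\pi(x)=\big(w(x)/w_\pi(x)\big)^{2n}\ge1 .$$

Every path starts with $T_0=\emptyset$ and ends with $T_l=[n]$. So there is a first index $j$ with $M_{T_{j+1}}\not\succ0$. We attach to $\pi$ the sets $T=T_j$ and $S=S_j$, which do not depend on $x$. Note that $M_T\succ0$. We call $\pi$ *admissible* if also $M_S\succ0$. Let $\log\theta_\pi(x)$ be the slope of $h_\pi$ on $[m_j,m_{j+1}]$.

**Lemma 3** *Fix $x>0$ and a path $\pi$, and write $\theta=\theta_\pi(x)$, $\kappa=\kappa_\pi(x)$. Then $T$ is $(\theta,\kappa)$-dominant, $S$ is $(\Gamma\theta,\kappa)$-dominant, and $\theta\le2n\kappa\lambda$. If $\kappa=1$, then $\pi$ is admissible.*

**Proof** Let $h$ be the least concave majorant of all points $(m(v),\log\mu_v(x))$. Then $h\ge h_{\pi'}$ for every path $\pi'$, with equality for some path. Hence $w=\exp\int h$.

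Put $\delta=\log(w/w_\pi)$. The function $h-h_\pi$ is nonnegative, is affine between consecutive integers, and vanishes at $0$ and $2n$. Its integral $\delta$ thus equals the sum of its values at the integers. It follows that $0\le h-h_\pi\le\delta$.

Let $\Lambda$ be the affine function that agrees with $h_\pi$ on $[m_j,m_{j+1}]$. The concave function $h-\Lambda$ takes values in $[0,\delta]$ on an interval of length at least one. It is therefore at most $2n\delta=\log\kappa$ on all of $[0,2n]$. Consequently, for every pair $v$,

$$\mu_v\theta^{-m(v)}\le\kappa\,\mu_{v_j}\theta^{-m_j}=\kappa\,\mu_{v_{j+1}}\theta^{-m_{j+1}}.$$

For $v=(U,U')$, the left side is the product of $|\det A_U|\theta^{-|U|}$ and $|\det A_{U'}|(\Gamma\theta)^{-|U'|}$. Varying one of the two sets at a time shows that $T_j$ and $T_{j+1}$ are $(\theta,\kappa)$-dominant, and that $S_j$ is $(\Gamma\theta,\kappa)$-dominant.

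Lemma 2, applied to $T_{j+1}$ and to $T_j$, gives $\theta/(2n\kappa)\le\lambda\le2n\kappa\theta$. If $M_S\not\succ0$, it also gives $\lambda\ge\Gamma\theta/(2n\kappa)$, so that $\Gamma\le4n^2\kappa^2$. This is impossible for $\kappa=1$. □

### 3.3 Local certificates

Fix an admissible path $\pi$ with sets $T,S$. Completing the square gives

$$q=\ell^TM_S\,\ell+q_S,\qquad \ell=x_S+M_S^{-1}M_{S,S^c}x_{S^c},\qquad q_S=x_{S^c}^T(M/S)x_{S^c}.$$

For $i\in S$ put $d_i=(M_S^{-1})_{ii}>0$. By the Cauchy–Schwarz inequality, $\ell_i^2\le d_i\,\ell^TM_S\ell$. So the quadratic forms $q-q_S$ and $q-q_S-\ell_i^2/d_i$ are positive semidefinite. Define

$$\tau=21n\sum_{a,b\notin T}|(M/T)_{ab}|\,x_ax_b,\qquad z_i=\frac{d_i\tau}{x_i^2},\qquad \eta_i=\frac{\ell_i}{x_i},$$

$$Z_\pi=1+\sum_{i\in S}z_i,\qquad R_\pi=Z_\pi\,q_S+\tau\sum_{i\in S}\eta_i^2 .$$

The Laurent polynomials $z_i$ have nonnegative coefficients, and

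$$Z_\pi q-R_\pi=(q-q_S)+\sum_{i\in S}z_i\big(q-q_S-\ell_i^2/d_i\big).$$

With $\chi=(x_1\cdots x_n)^2$, we conclude that

$$\chi Z_\pi\in\mathcal P_{2n},\qquad \chi\cdot(Z_\pi q-R_\pi)\in\mathcal Q_{2n}.\tag{20}$$

**Lemma 4** *Let $H=3024\,n^7$, let $x>0$, and write $\kappa=\kappa_\pi(x)$. Then $\widehat{R_\pi}(x)\le H\kappa^4\lambda$. If $\kappa\le2$, then also $R_\pi(x)\ge\lambda/4$.*

**Proof** Write $\theta=\theta_\pi(x)$. The terms of $\tau/(21n)$ are the moduli of the entries of $A/T$. So Lemmas 2 and 3 give

$$21n\lambda\le\tau\le42n^3\kappa\theta .$$

Next we apply Lemma 2(1) to $S$, at the threshold $\Gamma\theta$. We obtain

$$z_i=\tau\,(A_S^{-1})_{ii}\le\frac{\kappa^2}{4n},\qquad \widehat{q_S}\le2n^2\kappa\Gamma\theta,\qquad \widehat{\eta_i}=1+\sum_{b\notin S}\big|(A_S^{-1}A_{S,S^c})_{ib}\big|\le2n\kappa .$$

In particular $1\le Z_\pi\le1+\kappa^2/4\le2\kappa^2$. Therefore

$$\widehat{R_\pi}\le(1344+168)\,n^6\kappa^3\theta\le H\kappa^4\lambda,$$

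where the last step uses $\theta\le2n\kappa\lambda$.

Now let $\kappa\le2$, so that $Z_\pi\le2$. Extend $\eta$ by zero outside $S$, and put $u=\mathbf 1-\eta$. The point $\operatorname{Diag}(x)u$ agrees with $x$ outside $S$, and $\ell$ vanishes there. Hence $q_S(x)=u^TAu$.

If $\|\eta\|_\infty\le\frac12$, Lemma 1 gives $R_\pi\ge q_S\ge\lambda/4$. Otherwise $\|\eta\|_2^2>\frac14$, and so

$$q_S\ge-\lambda\|u\|_2^2\ge-\lambda(2n+2\|\eta\|_2^2)\ge-10n\lambda\|\eta\|_2^2 .$$

In this case $R_\pi\ge(\tau-20n\lambda)\|\eta\|_2^2\ge\lambda/4$. □

### 3.4 Proofs of Theorem 1 and Corollary 2

**Proof of Theorem 1** Set $s=\lceil\log_2(8HN)\rceil=O(n^2)$ and $p=2n(s+4)$. Summing over the admissible paths, define

$$\sigma_0=\chi\sum_\pi w_\pi^pZ_\pi,\qquad R=\chi\sum_\pi w_\pi^pR_\pi .$$

Then $R$ is a form of degree $D=4n^2p+2n+2=O(n^5)$. By (20),

$$\sigma_0\in\mathcal P_{D-2},\qquad \sigma_0q-R\in\mathcal Q_{D-2}.$$

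We check the hypothesis of Theorem 4. Fix $x>0$, and note that $(w_\pi/w)^p=\kappa_\pi^{-s-4}$. By Lemma 4, the paths with $\kappa_\pi>2$ satisfy

$$\sum_{\kappa_\pi>2}\kappa_\pi^{-s-4}\,\widehat{R_\pi}\le NH2^{-s}\lambda\le\lambda/8 .$$

Let $\Omega$ be the sum of $\kappa_\pi^{-s-4}$ over the admissible paths with $\kappa_\pi\le2$. A path maximizing $w_\pi(x)$ is admissible by Lemma 3, so $\Omega\ge1$. Using Lemma 4 again, we get

$$\frac{R}{\chi w^p}\ge\Big(\frac\Omega4-\frac18\Big)\lambda\ge\frac{\Omega\lambda}8,\qquad \frac{\widehat R}{\chi w^p}\le\Big(16H\Omega+\frac18\Big)\lambda\le17H\Omega\lambda .$$

Thus $R\ne0$, $\sigma_0\neq0$, and $R\ge\widehat R/(136H)$ on the positive orthant.

Apply Theorem 4 with $k=(136Hn)^2=O(n^{16})$. It gives a nonzero $\sigma_1\in\mathcal P_{kD}$ such that $\sigma_1R$ has nonnegative coefficients. Then

$$\sigma_1\sigma_0\,q=\sigma_1(\sigma_0q-R)+\sigma_1R\in\mathcal Q_{r(n)},$$

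where $r(n)=(k+1)D-2=O(n^{21})$ depends only on $n$. □

**Proof of Corollary 2** The $g_j$ span the space of affine functions. So there is a quadratic form $F$ on $\mathbb R^n$ with $F(g(y))=f(y)-f_{\min}$. Let $V$ be the linear span of $g(\mathbb R^d)$, and let $G$ be a positive semidefinite quadratic form with zero set $V$. The intersection of $V$ with the standard simplex is $g(K)$, and $F\ge0$ there.

By compactness, for each $\varepsilon>0$ the form $F+\varepsilon(\mathbf 1^Tx)^2+CG$ is copositive when $C$ is large enough. Apply Theorem 1 to this form and substitute $x=g(y)$. This gives

$$\sigma_\varepsilon(g)\,(f-f_{\min}+\varepsilon)\in\mathcal Q_{r(n)}(g),$$

with $\sigma_\varepsilon\in\mathcal P_{r(n)}$ normalized by $\sigma_\varepsilon(\mathbf 1)=1$. Let $\varepsilon\to0$ along a sequence for which $\sigma_\varepsilon$ converges. The limit has nonnegative coefficients summing to one, so it is positive on the interior of $K$ after substitution. As $\mathcal Q_{r(n)}(g)$ is closed, the claim follows for $r=r(n)$. For larger $r$, multiply by powers of $\sum_jg_j=1$. □

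## 4 Exponential convergence with a fixed multiplier

We keep the notation $q$, $A$ and $\lambda$, and again assume $M\not\succeq0$. The minors of $M$ are now arbitrary. The local certificate in this section has the same shape for all matrices. With $\bar u=\mathbf 1^Tu/n$, let

$$Q(u)=\tfrac14\bar u^2-(4n+2)\|u-\bar u\mathbf 1\|_2^2=\sum_{i,j}Q_{ij}u_iu_j .$$

One checks that

$$\sum_{i,j}Q_{ij}=\tfrac14,\qquad \sum_{i,j}|Q_{ij}|\le\tfrac14+2n(4n+2)\le13n^2.\tag{21}$$

**Lemma 5** *For all $x>0$ and $u\in\mathbb R^n$, we have $u^TA(x)u\ge\lambda(x)Q(u)$.*

**Proof** By homogeneity and continuity we may assume $u=\mathbf 1+v$ with $v\perp\mathbf 1$. If $\|v\|_2\le\frac12$, use Lemma 1. Otherwise $(4n+1)\|v\|_2^2\ge n+\frac14$, and hence $u^TAu\ge-\lambda(n+\|v\|_2^2)\ge\lambda Q(u)$. □

**Proof of Theorem 2** The claim is trivial if $\delta_r\ge1$, so assume $\delta_r<1$. Put

$$k=1400n^2,\qquad \varepsilon=\frac{\delta_r}{3n},\qquad E=I+\varepsilon\mathbf 1\mathbf 1^T.$$

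The entries of $EME$ and $M$ differ by at most $2n\varepsilon+n^2\varepsilon^2\le\delta_r$. So the form $q(x)+\delta_r(\mathbf 1^Tx)^2-q(Ex)$ has nonnegative coefficients. It suffices to prove that $\sigma_r\,q(Ex)\in\mathcal Q_r$.

For $\beta\in\mathbb Z^n$, define

$$s_\beta=e^{-\|\beta\|_2^2/k},\qquad c(\beta)=(e^{2\beta_a/k})_{a\in[n]},\qquad \tilde c(\beta)=Ec(\beta),\qquad \lambda_\beta=\lambda(\tilde c(\beta)),$$

$$N_\beta(x)=\lambda_\beta\,Q\big(\operatorname{Diag}(\tilde c(\beta))^{-1}Ex\big).$$

By Lemma 5, each form $q(Ex)-N_\beta(x)$ is positive semidefinite. We are therefore done once we show that $\sum_{|\beta|=r}s_\beta x^\beta N_\beta(x)$ has nonnegative coefficients.

Fix $\gamma\in\mathbb N^n$ with $|\gamma|=r+2$. The matrix with entries $P_{ia}=E_{ia}c_a(\gamma)/\tilde c_i(\gamma)$ is row stochastic. For $\beta=\gamma-e_a-e_b$ we have

$$s_\beta=s_\gamma\,c_a(\gamma)c_b(\gamma)\,e^{-\|e_a+e_b\|_2^2/k}.$$

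So the coefficient of $x^\gamma$ equals

$$s_\gamma\lambda_\gamma\sum_{i,j,a,b}Q_{ij}P_{ia}P_{jb}\,\omega_{ijab}.\tag{22}$$

Here $\omega_{ijab}=0$ if $\beta=\gamma-e_a-e_b$ has a negative entry, and otherwise

$$\omega_{ijab}=e^{-\|e_a+e_b\|_2^2/k}\cdot\frac{\lambda_\beta}{\lambda_\gamma}\cdot\frac{\tilde c_i(\gamma)\tilde c_j(\gamma)}{\tilde c_i(\beta)\tilde c_j(\beta)} .$$

Consider the second case. We have $e^{-4/k}\tilde c(\gamma)\le\tilde c(\beta)\le\tilde c(\gamma)$ entrywise. By Lemma 1, this gives $e^{-8/k}\le\lambda_\beta/\lambda_\gamma\le1$. Hence $e^{-12/k}\le\omega_{ijab}\le e^{8/k}$, and so $|\omega_{ijab}-1|\le12/k$.

The first case requires $\gamma_a\le1$ or $\gamma_b\le1$. Some entry of $\gamma$ is at least $r/n$, so $\tilde c_i(\gamma)\ge\varepsilon e^{2r/(nk)}$ for every $i$. Thus, whenever $\gamma_a\le1$,

$$P_{ia}\le\frac3\varepsilon\,e^{-2r/(nk)}=\frac9{2000\,n^3}.$$

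For fixed $i,j$, the terms with $\omega_{ijab}=0$ therefore have total weight $\sum P_{ia}P_{jb}\le18/(2000n^2)$.

By (21), the sum in (22) is at least

$$\frac14-13n^2\Big(\frac{12}{1400n^2}+\frac{18}{2000n^2}\Big)>0 .\qquad\square$$

## 5 On the degree bound and the quadratic assumption

We first show that the level must grow with $n$. The proof counts zeros on a curve, in the spirit of the lower bounds in [3].

**Proof of Theorem 3** Suppose that $2D<n$. Among all pairs $(\sigma,\rho)$ as in the statement, choose one with $\deg\sigma$ minimal.

The polynomial $\rho=\sigma f$ vanishes at the $n$ vertices of $K$. Its terms $g^\beta p^2$ are nonnegative on $K$, so each of them vanishes at all vertices too. Each $g_j$ vanishes at exactly two vertices. Hence $p$ has at least $n-2|\beta|>2\deg p$ zeros on the unit circle, and so it is divisible by $f$.

It follows that $\rho=f^2\rho'$, where $\rho'\ne0$ is again a sum of terms of the allowed type. But then $\rho'f=\sigma$ and $\deg\rho'=\deg\sigma-2$. This contradicts minimality.

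For the last claim, a certificate for $f$ at level $r$ has $D\le r+2$. Moreover, the proof of Corollary 2 applies to any level at which Theorem 1 holds. □

Next we show that Theorem 1 cannot extend to quartic forms on the orthant, whatever the degree of the multiplier.

**Example 1** Let $F$ be a nonnegative quartic form in four variables that is not a sum of squares, such as the Choi–Lam form [6]. Put $f(x)=F(x_1-x_5,\dots,x_4-x_5)$. Suppose that $\sigma f$ is a sum of terms $x^\beta p^2$, where $\sigma\neq0$ has nonnegative coefficients. Substitute $x_5=1$ and $x_i=1+ty_i$ for $i\le4$, and compare the terms of lowest order in $t$. This expresses $\sigma(\mathbf 1)F(y)$ as a sum of squares. Since $\sigma(\mathbf 1)>0$, we have a contradiction.

## 6 Conclusions

We have shown that every quadratic inequality valid on a polytope has an exact sum-of-squares certificate, with a multiplier, whose degree is polynomial in the number of facets. In particular, Hilbert's 17th problem has a solution of polynomial degree for even quartic forms. If the multiplier is fixed in advance, a discrete Gaussian gives exponential convergence on the simplex.

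These results concern the degree of certificates and do not give efficient algorithms. At level $r(n)$ the semidefinite program has $2^{O(n\log n)}$ blocks of size $n$, and for rational $M$ we have not bounded the bit size of a certificate.

Several questions remain. The optimal level in Theorem 1 lies between $n/2-2$ and $O(n^{21})$, and we have made no attempt to lower the exponent. We do not know whether Theorem 1 holds for cubic forms. Above all, we have not obtained a bound polynomial in $n$ for Hilbert's 17th problem for arbitrary quartics. Example 1 shows that multipliers with nonnegative coefficients cannot achieve this, since the multiplier may be forced to vanish in the interior of the domain.

## References

1. Artin, E.: Über die Zerlegung definiter Funktionen in Quadrate. Abh. Math. Sem. Univ. Hamburg 5 (1927)
2. Blekherman, G., Gouveia, J., Pfeiffer, J.: Sums of squares on the hypercube. Math. Z. 284 (2016)
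3. Blekherman, G., Smith, G.G., Velasco, M.: Sharp degree bounds for sum-of-squares certificates on projective curves. J. Math. Pures Appl. 129 (2019)
4. Bodirsky, M., Kummer, M., Thom, A.: Spectrahedral shadows and completely positive maps on real closed fields. arXiv:2206.06312
5. Bomze, I.M., de Klerk, E.: Solving standard quadratic optimization problems via linear, semidefinite and copositive programming. J. Global Optim. 24 (2002)
6. Choi, M.-D., Lam, T.-Y.: Extremal positive semidefinite forms. Math. Ann. 231 (1977)
7. Goreinov, S.A., Tyrtyshnikov, E.E.: The maximal-volume concept in approximation by low-rank matrices. Contemp. Math. 280 (2001)
8. Gurvits, L.: Van der Waerden/Schrijver–Valiant like conjectures and stable (aka hyperbolic) homogeneous polynomials: one theorem for all. Electron. J. Combin. 15 (2008)
9. Handelman, D.: Positive polynomials and product type actions of compact groups. Mem. Amer. Math. Soc. 320 (1985)
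10. Laurent, M., Vargas, L.F.: Exactness of Parrilo's conic approximations for copositive matrices and associated low order bounds for the stability number of a graph. Math. Oper. Res. 48 (2023)
11. Lombardi, H., Perrucci, D., Roy, M.-F.: An elementary recursive bound for effective Positivstellensatz and Hilbert's 17th problem. Mem. Amer. Math. Soc. 1277 (2020)
12. Mehrmann, V., Poloni, F.: Doubling algorithms with permuted Lagrangian graph bases. SIAM J. Matrix Anal. Appl. 33 (2012)
13. Murty, K.G., Kabadi, S.N.: Some NP-complete problems in quadratic and nonlinear programming. Math. Program. 39 (1987)
14. Newman, D.J.: Rational approximation to $|x|$. Michigan Math. J. 11 (1964)
15. Nie, J., Yang, Z., Zhang, X.: A complete semidefinite algorithm for detecting copositive matrices and tensors. SIAM J. Optim. 28 (2018)
16. Parrilo, P.A.: Structured semidefinite programs and semialgebraic geometry methods in robustness and optimization. PhD thesis, Caltech (2000)
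17. Peña, J., Vera, J., Zuluaga, L.F.: Computing the stability number of a graph via linear and semidefinite programming. SIAM J. Optim. 18 (2007)
18. Powers, V., Reznick, B.: A new bound for Pólya's theorem with applications to polynomials positive on polyhedra. J. Pure Appl. Algebra 164 (2001)
19. Schweighofer, M., Vargas, L.F.: Sum-of-squares certificates for copositivity via test states. SIAM J. Appl. Algebra Geom. 8 (2024)
20. Slot, L., Laurent, M.: Near-optimal analysis of Lasserre's univariate measure-based bounds for multivariate polynomial optimization. Math. Program. 188 (2021)
21. Stengle, G.: A Nullstellensatz and a Positivstellensatz in semialgebraic geometry. Math. Ann. 207 (1974)
22. Taveira Blomenhofer, A., Gribling, S., Henrion, D., Korda, M., Kumar, P., Magron, V., Slot, L., Vargas, L.F., Vera, J.: Optimal degree bounds for sum-of-squares representations. arXiv:2610.24638
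23. Tsatsomeros, M.J.: Principal pivot transforms: properties and applications. Linear Algebra Appl. 307 (2000)
24. Ye, Y.: On affine scaling algorithms for nonconvex quadratic programming. Math. Program. 56 (1992)
25. Zelditch, S.: Bernstein polynomials, Bergman kernels and toric Kähler varieties. J. Symplectic Geom. 7 (2009)
26. Zhao, Y., Gan, T.: Sharp degree bounds for Putinar certificates in terms of the positivity margin via analytic sums of squares. arXiv:2610.26976
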